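\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\rank}{\operatorname{rank}}

\title{Rigidity from Finitely Many Closed Geodesics in Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed negatively curved locally symmetric manifold, scaled so that its largest sectional curvature is $-1$. It is known that the lengths of finitely many closed geodesics determine the metric of $M$ approximately, and that they cannot determine it exactly among negatively curved metrics. We show that they do determine it exactly among metrics of curvature at most $-1$. More generally, a fixed finite set of translation lengths characterizes the symmetric space among all $\CAT(-1)$ actions of $\pi_1(M)$, and controls the whole marked length spectrum linearly. In dimension at least three we obtain a similar theorem for a finite part of the unmarked length spectrum.
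\end{abstract}

\maketitle

\section{Introduction}

The short closed geodesics of a negatively curved manifold control the long ones, up to an error. Let $g$ and $g_0$ be metrics on a closed manifold with curvature in a fixed negative interval, and write $\ell_g(\gamma)$ for the length of the closed geodesic in the free homotopy class $\gamma$. Suppose that $|\ell_g/\ell_{g_0}-1|\leq\epsilon$ on the classes of length at most $L$, where $L$ is large and $\epsilon$ is small. Cantrell--Reyes \cite{cr}, sharpening a theorem of Butt \cite{butt}, proved that then
\begin{equation}\label{approx}
\left|\frac{\ell_g(\gamma)}{\ell_{g_0}(\gamma)}-1\right|\leq \epsilon+\frac{C}{L}\qquad\text{for all }\gamma\neq 1 .
\end{equation}
The right side of (\ref{approx}) stays positive when $\epsilon=0$. Some error is unavoidable, because a metric can be perturbed away from any finite collection of closed geodesics. Both papers address the question of how much a finite part of the marked length spectrum says about a metric of variable curvature, and both give approximate answers. Is there a natural infinite-dimensional class of metrics in which the answer is exact?

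We prove that, for locally symmetric metrics, the sharp upper bound on curvature defines such a class. Throughout, $H$ is a real, complex, quaternionic or octonionic hyperbolic space of real dimension at least two, scaled so that its largest sectional curvature is $-1$. We fix a closed manifold $M=\Gamma\backslash H$ and write $\ell_0(\gamma)$ for the translation length of $\gamma\in\Gamma$ on $H$.

\begin{thm}\label{riem}
There is a finite set $F\subset\Gamma$ with the following property. Let $N$ be a closed Riemannian manifold with sectional curvature at most $-1$, and let $\theta:\Gamma\to\pi_1(N)$ be an isomorphism. If the closed geodesic representing $\theta(\gamma)$ has length $\ell_0(\gamma)$ for every $\gamma\in F$, then $\theta$ is induced by an isometry $M\to N$.
\end{thm}

No lower curvature bound is imposed on $N$, and $N$ is not assumed to be close to $M$. To our knowledge the theorem is new even for surfaces. It follows from a statement about arbitrary isometric actions. When $\Gamma$ acts on a metric space $X$, put $\ell_X(\gamma)=\lim_{j\to\infty}d(p,\gamma^jp)/j$, and for a finite set $F\subset\Gamma$ put
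\[
D_F(X)=\max_{\gamma\in F}|\ell_X(\gamma)-\ell_0(\gamma)|.
\]

\begin{thm}\label{main}
There are a finite set $F\subset\Gamma\setminus\{1\}$ and a constant $C$ such that every isometric action of $\Gamma$ on a complete $\CAT(-1)$ space $X$ satisfies
\begin{equation}\label{linear}
\left|\frac{\ell_X(\gamma)}{\ell_0(\gamma)}-1\right|\leq C\,D_F(X)\qquad\text{for all }\gamma\neq1 .
\end{equation}
If $D_F(X)=0$, then there is a $\Gamma$-equivariant isometric embedding $H\to X$.
\end{thm}

Unlike (\ref{approx}), inequality (\ref{linear}) has no additive term. The space $X$ need not be locally compact, and the action need not be discrete or cocompact.

The marking can also be removed. By the \textit{length spectrum up to $L$} of a closed negatively curved manifold we mean the list, with multiplicities, of those lengths of nontrivial free homotopy classes that are at most $L$.

\begin{thm}\label{unmarked}
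Suppose that $\dim M\geq3$. There is $L=L(M)$ with the following property. If $N$ is a closed Riemannian manifold homotopy equivalent to $M$, has sectional curvature at most $-1$, and has the same length spectrum up to $L$ as $M$, then $N$ is isometric to $M$.
\end{thm}

\begin{rem}
The proofs use compactness, and give no estimate for $F$, $C$ or $L$.
\end{rem}

In Section \ref{examples} we observe that the bound $-1$ cannot be replaced by any larger number. We also observe that among surfaces of curvature at most $-1$, the hyperbolic ones are exactly those determined by finitely many lengths. We do not know whether this converse holds in general.

\begin{quest}
Suppose that a closed manifold of curvature at most $-1$ is determined, among such manifolds, by finitely many marked lengths. Must it be locally symmetric?
\end{quest}

\subsection{Related Work}

The conjecture that the full marked length spectrum determines a negatively curved metric appears in Burns--Katok \cite{bk}. Otal \cite{otal} and Croke \cite{croke} proved it for surfaces. Hamenst\"adt \cite{ham}, using the entropy theorem of Besson--Courtois--Gallot \cite{bcg}, proved it when one metric is locally symmetric, and Guillarmou--Lefeuvre \cite{gl} proved it for nearby metrics.

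The closest predecessor of Theorem \ref{main} is the work of Bourdon \cite{b96}. He showed that a cross ratio preserving map from $\partial H$ to the boundary of a $\CAT(-1)$ space extends to an isometric embedding. This gives the last assertion of Theorem \ref{main} when \textit{all} translation lengths agree, and we use his argument at the end of our proof.

Finitely many lengths determine a point of Teichm\"uller space, which is finite dimensional. For Outer space even this fails, by Smillie--Vogtmann \cite{sv}. In variable curvature, Cantrell \cite{can23,can26} has found sparse infinite sets of classes that determine the whole marked length spectrum. For finite sets, besides (\ref{approx}), there are Butt's estimates for the distance between metrics with nearby spectra \cite{buttq} and the finite Liv\v{s}ic theorems of S.~Katok \cite{skatok} and DeWitt--Durham--Marshall Reber--O'Hare \cite{ddmo}. For local rigidity of the full unmarked spectrum see \cite{ddmo} and Humbert \cite{hum}.

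Schroeder--Ziller \cite{sz} proved that symmetric spaces resist local deformations that respect a sharp curvature bound. This explains why the perturbation mentioned above does not contradict Theorem \ref{riem}. It says nothing about metrics that differ from the symmetric one everywhere.

\subsection{Outline}

An action whose lengths are close to $\ell_0$ induces a metric on $\partial H$. We compare it with the standard metric through the logarithm $u$ of their quotient. If Theorem \ref{main} fails, we obtain a sequence $u_k\to0$ whose length deviations are much smaller than $u_k$ itself. We rescale $u_k$ to have norm one, and reach a contradiction in two steps.

The first step is dynamical. A closing argument and the ergodicity of the geodesic flow show that the rescaled functions tend to zero weakly.

The second step, Proposition \ref{pointwise}, is the main point of the paper. The curvature bound gives the Ptolemy inequality on the boundary, and for $H$ this is an equality on a large family of circles. The rescaled functions therefore satisfy a one-sided inequality along each of these circles. We show that this prevents them from oscillating or concentrating, so that weak convergence implies convergence in norm.

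Section \ref{proofmain} carries this out. Section \ref{proofunmarked} deduces Theorem \ref{unmarked}, and Section \ref{examples} contains the examples.

\section{Background}

Constants denoted $C$ depend only on $H$, $\Gamma$ and the choices fixed below, unless we say otherwise.

\subsection{}\label{boundary}

Let $X$ be a complete $\CAT(-1)$ space with base point $o$. The Gromov product $(\cdot|\cdot)_p$ extends continuously to $\partial X$, and $\rho_p(\xi,\eta)=e^{-(\xi|\eta)_p}$ is a metric on $\partial X$ bounded by $1$. If $\beta_\xi(p)=\lim_{z\to\xi}(d(p,z)-d(o,z))$ is the Busemann function, then
\begin{equation}\label{change}
\rho_p(\xi,\eta)=\rho_o(\xi,\eta)\exp\left(-\tfrac12\beta_\xi(p)-\tfrac12\beta_\eta(p)\right).
\end{equation}
Distinct points $\xi,\eta\in\partial X$ are joined by a unique geodesic, which consists of the points $p$ with $\rho_p(\xi,\eta)=1$. Angle comparison gives
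\begin{equation}\label{angle}
\rho_p(\xi,\eta)\geq\sin\left(\tfrac12\angle_p(\xi,\eta)\right),
\end{equation}
with equality in the hyperbolic plane. These facts are due to Bourdon \cite{b95}; see \cite{dsu} for spaces that are not proper.

Foertsch--Schroeder \cite{fs} (see also \cite[Theorem 5.1]{ns}) proved that $\rho=\rho_p$ satisfies the \textit{Ptolemy inequality}
\begin{equation}\label{ptolemy}
\rho(x_1,x_3)\rho(x_2,x_4)\leq\rho(x_1,x_2)\rho(x_3,x_4)+\rho(x_1,x_4)\rho(x_2,x_3)
\end{equation}
for all quadruples of distinct points. This property survives multiplication of $\rho(\xi,\eta)$ by a factor $e^{a(\xi)+a(\eta)}$.

\subsection{}\label{symmetric}

Let $G$ be the isometry group of $H$, let $S=\partial H$, and let $S^{(2)}$ be the space of ordered pairs of distinct points of $S$. The group $G$ acts analytically and transitively on $S^{(2)}$. Fix $o\in H$, write $\rho_0=\rho_o$, and let $m$ be the visual probability measure at $o$. The weight
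\[
w(\xi,\eta)=1+|\log\rho_0(\xi,\eta)|
\]
is integrable in $\eta$, and the functions $w(\xi,\cdot)$ are uniformly integrable. The group $\Gamma$ acts ergodically on $(S^{(2)},m\otimes m)$, since the geodesic flow of $M$ is ergodic. It acts properly and cocompactly on the space of distinct triples. We call a triple \textit{$r$-separated} if its three $\rho_0$-distances are at least $r$.

We recall some structure theory \cite{hel}. Fix distinct points $0,\infty\in S$. They determine root spaces $\mathfrak g_{\pm\alpha}$ and $\mathfrak g_{\pm2\alpha}$, the latter being trivial in the real case. The nilpotent group $\mathcal N=\exp(\mathfrak g_\alpha\oplus\mathfrak g_{2\alpha})$ fixes $\infty$ and acts simply transitively on $S\setminus\{\infty\}$, while $\exp(\mathfrak g_{-\alpha})$ fixes $0$.

Put $V=\mathfrak g_\alpha$. Since $V$ generates the Lie algebra of $\mathcal N$, products of boundedly many elements of $\exp V$ fill a neighborhood of the identity. Applying dilations, we find $J$ such that every element of $\mathcal N$ is a product of $J$ elements of $\exp V$.

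For $Y\in V\setminus\{0\}$, the curve $t\mapsto\exp(tY)0$, together with $\infty$, bounds a totally geodesic plane of curvature $-1$. On this circle the cross ratios of $\rho_0$ are the usual cross ratios in the coordinate $t$. In particular (\ref{ptolemy}) is an equality for cyclically ordered points on this circle or on any of its $G$-translates.

The Cartan involution gives a linear isomorphism $Y\mapsto\overline Y$ from $V$ to $\mathfrak g_{-\alpha}$. For a suitable Euclidean norm on $V$, a computation in $SL_2(\mathbb R)$ shows that
\begin{equation}\label{sl2}
\exp(s\overline Y)\infty=\exp\left(\frac{Y}{s|Y|^2}\right)0\qquad(s\neq0,\ Y\neq0).
\end{equation}
The velocities at $s=0$ of the curves $s\mapsto g\exp(s\overline Y)\infty$ form the \textit{horizontal space} at $g\infty$. These spaces define a bracket generating distribution $\mathcal H$ on $S$. In the real case $\mathcal H=TS$.

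\subsection{}\label{coarse}

Fix a finite symmetric generating set $A\ni1$ of $\Gamma$, with word length $|\cdot|$. Breuillard--Fujiwara \cite[Theorem 1.4]{bf} proved that there is a universal constant $C_0$ such that every action on a $\CAT(-1)$ space satisfies
\begin{equation}\label{bochi}
\inf_{p\in X}\max_{a\in A}d(p,ap)\leq\max_{\gamma\in A^2}\ell_X(\gamma)+C_0 .
\end{equation}
We also use the Abels--Margulis--Soifer lemma in the form stated in \cite[Section 3]{cr}: there is a finite set $B\subset\Gamma$ such that $\max_{b\in B}\ell_0(\gamma b)\geq d(o,\gamma o)-C$ for all $\gamma\in\Gamma$.

Call an action on a complete $\CAT(-1)$ space $X$ \textit{admissible} if its orbit maps are quasi-isometric embeddings. There is then an equivariant embedding $\phi:S\to\partial X$. Given a base point $o_X$, the metric $\rho_X(\xi,\eta)=\rho_{o_X}(\phi\xi,\phi\eta)$ satisfies
\begin{equation}\label{holder}
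\lambda^{-1}\rho_0^{\lambda}\leq\rho_X\leq\lambda\rho_0^{1/\lambda},
\end{equation}
where $\lambda$ depends only on the quasi-isometry constants of the orbit map at $o_X$ \cite{cdp}.

\begin{lem}\label{uniform}
Suppose that $\ell_{X_k}(\gamma)\to\ell_0(\gamma)$ for each $\gamma$. Then $X_k$ is admissible for large $k$, and base points can be chosen so that (\ref{holder}) holds with $\lambda$ independent of $k$.
\end{lem}

\begin{proof}
By (\ref{bochi}) there are points $o_k$ that the generators move a uniformly bounded distance. For fixed $\gamma$ and all large $k$ we then have
\[
d(o_k,\gamma o_k)\geq\max_{b\in B}\ell_{X_k}(\gamma b)-C\geq d(o,\gamma o)-C',
\]
with $C'$ independent of $\gamma$ and $k$. So for each $R$ and all large $k$, the orbit map sends word geodesics of length at most $R$ to quasi-geodesics whose constants depend on neither $R$ nor $k$. In a hyperbolic space, a path that is quasi-geodesic on a sufficiently large scale is a global quasi-geodesic with controlled constants \cite[Chapter 3]{cdp}. The orbit maps are therefore uniform quasi-isometric embeddings for large $k$.
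\end{proof}

\section{Proof of Theorems \ref{riem} and \ref{main}}\label{proofmain}

\subsection{}

We begin with the linear space in which the comparison takes place.

\begin{defn}
A \textit{kernel} is a continuous symmetric function $u:S^{(2)}\to\mathbb R$ with $\|u\|:=\sup|u|/w<\infty$, such that for each $\gamma\in\Gamma$ there is a function $c_\gamma$ on $S$ with
\begin{equation}\label{equiv}
u(\gamma\xi,\gamma\eta)=u(\xi,\eta)+c_\gamma(\xi)+c_\gamma(\eta).
\end{equation}
It is \textit{normalized} if $\overline u(\xi):=\int u(\xi,\eta)\,dm(\eta)$ vanishes for every $\xi$.
\end{defn}

Put $T(\xi;\eta,\zeta)=u(\xi,\eta)+u(\xi,\zeta)-u(\eta,\zeta)$. For distinct $\xi,\eta,\zeta$, equation (\ref{equiv}) gives
\begin{equation}\label{three}
2c_\gamma(\xi)=T(\gamma\xi;\gamma\eta,\gamma\zeta)-T(\xi;\eta,\zeta).
\end{equation}
So $c_\gamma$ is unique and continuous, and $c_{\gamma\delta}=c_\gamma\circ\delta+c_\delta$. For $\gamma\neq1$ with attracting fixed point $\gamma^+$, define the \textit{period}
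\[
\per_u(\gamma)=-2c_\gamma(\gamma^+).
\]
Adding a function $a(\xi)+a(\eta)$, with $a$ continuous, does not change the periods. Hence
\[
u^\natural(\xi,\eta)=u(\xi,\eta)-\overline u(\xi)-\overline u(\eta)+\int\overline u\,dm
\]
is a normalized kernel with the same periods as $u$. Moreover $\|u^\natural\|\leq C\|u\|$.

For an admissible action, (\ref{holder}) and (\ref{change}) show that $\log(\rho_X/\rho_0)$ is a kernel, with
\[
c_\gamma(\xi)=-\tfrac12\left(\beta_{\phi\xi}(\gamma^{-1}o_X)-\beta_\xi(\gamma^{-1}o)\right).
\]
At $\xi=\gamma^+$ the two Busemann terms are the two translation lengths. We set $u_X=(\log(\rho_X/\rho_0))^\natural$, which by (\ref{change}) does not depend on $o_X$. Then
\begin{equation}\label{periods}
\per_{u_X}=\ell_X-\ell_0,
\end{equation}
and $\rho_0e^{u_X}$ satisfies the Ptolemy inequality.

\begin{lem}\label{local}
There is $r>0$ such that, with $|u|_r=\sup\{|u(\xi,\eta)|:\rho_0(\xi,\eta)\geq r\}$, every kernel satisfies
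\[
\sup|c_\gamma|\leq C|\gamma|\,|u|_r,\qquad\|u\|\leq C|u|_r,\qquad|\per_u(\gamma)|\leq C\|u\|\ell_0(\gamma).
\]
\end{lem}

\begin{proof}
Every point of $S$ belongs to a $\frac12$-separated triple. Choose $r\leq e^{-\operatorname{diam}M}$ so small that the images of such triples under $A$ are $r$-separated. Then (\ref{three}) gives $\sup|c_a|\leq3|u|_r$ for $a\in A$, and the first inequality follows from the cocycle identity.

Given $(\xi,\eta)$, the geodesic joining them passes within $Cw(\xi,\eta)$ of $o$. It therefore passes within $\operatorname{diam}M$ of a point $\gamma o$ with $|\gamma|\leq Cw(\xi,\eta)$. Thus $\rho_0(\gamma^{-1}\xi,\gamma^{-1}\eta)\geq r$, and (\ref{equiv}) gives the second inequality.

For the third, apply the first to $c_{\gamma^j}(\gamma^+)=jc_\gamma(\gamma^+)$, and use that $\lim|\gamma^j|/j\leq C\ell_0(\gamma)$.
\end{proof}

\subsection{}

Next we show that kernels with small periods are weakly small. This part does not use the Ptolemy inequality. It is a variant of the usual proofs of marked length spectrum rigidity by closing and ergodicity; compare \cite{furman}. The important feature of the next lemma is that its constant does not depend on $K$.

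\begin{lem}\label{closing}
There is a constant $C_1$ such that for each compact $K\subset S^{(2)}$ there is a finite set $F_K\subset\Gamma\setminus\{1\}$ with
\[
\sup_K|u|\leq C_1\|u\|+\max_{\gamma\in F_K}|\per_u(\gamma)|
\]
for every kernel $u$.
\end{lem}

\begin{proof}
Choose $r_1>0$ so that every distinct triple has an $r_1$-separated $\Gamma$-translate. No point of $S$ is fixed by $\Gamma$. By compactness there are a finite set $\Delta\subset\Gamma$ and $r_2>0$ such that, for all $\xi,\omega'\in S$, some $\delta\in\Delta$ has $\rho_0(\delta\omega',\xi)\geq3r_2$.

It suffices to treat pairs $(\xi,\eta)\in K$ for which $\tau=\rho_0(\xi,\eta)$ is below a threshold depending only on $r_1$, $r_2$ and $\Delta$. Choose $\omega$ with $\rho_0(\xi,\omega)=1$, so that $\rho_0(\eta,\omega)\geq\frac12$. Choose $\gamma_0\in\Gamma$ making $(\xi,\eta,\omega)$ $r_1$-separated, and denote images under $\gamma_0$ by primes. Choose $\delta\in\Delta$ as above for $\xi$ and $\omega'$, and put $h=\delta\gamma_0$.

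Let $E=\{z:\rho_0(z,\xi)\geq r_2\}$. For $z\in E$, invariance of the cross ratio gives
\[
\frac{\rho_0(z',\omega')\rho_0(\xi',\eta')}{\rho_0(z',\xi')\rho_0(\omega',\eta')}
=\frac{\rho_0(z,\omega)\rho_0(\xi,\eta)}{\rho_0(z,\xi)\rho_0(\omega,\eta)}\leq\frac{2\tau}{r_2},
\]
and so $\rho_0(z',\omega')\leq2\tau/(r_1r_2)$. For small $\tau$ it follows that $hE$ lies within $r_2$ of $\delta\omega'$. Thus $hE$ is a proper subset of $E$. Hence $h\neq1$, and its attracting fixed point $z$ lies in $E$.

For small $\tau$ the triple $(z',\xi',\eta')$ is $\frac12r_1$-separated. Therefore $(z,h\xi,h\eta)=\delta(z',\xi',\eta')$ is $r_3$-separated for a fixed $r_3>0$. Also $z$ is at distance at least $\frac12r_2$ from both $\xi$ and $\eta$. Now (\ref{three}) gives
\[
-\per_u(h)=T(z;h\xi,h\eta)-u(z,\xi)-u(z,\eta)+u(\xi,\eta),
\]
and all terms on the right except the last are bounded by a constant times $\|u\|$.

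Finally, as $(\xi,\eta)$ ranges over $K$, the triples $(\xi,\eta,\omega)$ stay in a compact set of distinct triples. By properness only finitely many $\gamma_0$ occur, and hence only finitely many $h$.
\end{proof}

We say that $u_k\to0$ \textit{weakly} if $\int\psi u_k\,d(m\otimes m)\to0$ for every integrable $\psi$ with compact support in $S^{(2)}$.

\begin{prop}\label{weak}
Let $u_k$ be normalized kernels with bounded norms, and suppose that $\per_{u_k}(\gamma)\to0$ for every $\gamma\neq1$. Then $u_k\to0$ weakly.
\end{prop}

\begin{proof}
We may assume $\|u_k\|\leq1$. Any subsequence has a further subsequence along which $u_k/w$ converges weak-$*$ in $L^\infty(m\otimes m)$, say to $U/w$. By Lemma \ref{local} we can arrange that for each $\gamma$ the cocycles $c^k_\gamma$ also converge weak-$*$, say to $c_\gamma\in L^\infty(m)$. We must show that $U=0$.

By Lemma \ref{closing} and (\ref{three}), we have $|U|\leq C_1$ and $|c_\gamma|\leq3C_1$ almost everywhere, for every $\gamma$. Since $\Gamma$ preserves the class of $m$, equation (\ref{equiv}) and the cocycle identity pass to the limit.

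Put $b=\sup_\gamma c_\gamma\in L^\infty(m)$. The cocycle identity gives $b\circ\delta=b-c_\delta$ for $\delta\in\Gamma$. So $U(\xi,\eta)+b(\xi)+b(\eta)$ is $\Gamma$-invariant, and by ergodicity it is constant. Thus $U(\xi,\eta)=a(\xi)+a(\eta)$ for some bounded $a$. The normalization also passes to the limit, because $w$ is integrable. It gives $a+\int a\,dm=0$, and so $a=0$.
\end{proof}

\subsection{}

We now bring in the curvature bound. The group $\Gamma$ plays no role in the following statement.

\begin{prop}\label{pointwise}
Let $f_k$ be continuous symmetric functions on $S^{(2)}$, and let $\epsilon_k>0$ tend to zero. Assume that:
\begin{enumerate}
\item the norms $\|f_k\|$ are bounded;
\item $\rho_0e^{\epsilon_kf_k}$ satisfies the Ptolemy inequality;
\item $f_k\to0$ weakly, and $\overline{f_k}\to0$ uniformly on $S$.
\end{enumerate}
Then $f_k\to0$ uniformly on compact subsets of $S^{(2)}$.
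\end{prop}

The model is the classical fact that monotone functions which converge weakly to a continuous function converge locally uniformly. Here the monotonicity is that of the increment $f_k(\xi,\eta)-f_k(\xi,\eta')$, as $\xi$ moves along a circle through $\eta$ and $\eta'$. It holds up to a small error, as the next lemma shows. Constants in the rest of this subsection and the next may depend on $\sup_k\|f_k\|$.

\begin{lem}\label{monotone}
Assume (1) and (2). Let $Z$ be a compact subset of $G\times(V\setminus\{0\})\times(0,\infty)$. For $(g,Y,t)\in Z$ and small $s\neq0$, put
\[
\xi=g\infty,\quad\xi'=g\exp(s\overline Y)\infty,\quad\eta=g0,\quad\eta'=g\exp(tY)0 .
\]
There is $C_Z$ such that, for every small $\sigma>0$ and for $\sigma\leq|s|\leq2\sigma$,
\[
\operatorname{sign}(s)\Big(\big[f_k(\xi,\eta)-f_k(\xi,\eta')\big]-\big[f_k(\xi',\eta)-f_k(\xi',\eta')\big]\Big)\geq-C_Z\sigma|\log\sigma|-o(1).
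\]
For fixed $\sigma$, the term $o(1)$ tends to zero as $k\to\infty$, uniformly in $g,Y,t,s$.
\end{lem}

\begin{proof}
By (\ref{sl2}), the points $\xi,\xi',\eta,\eta'$ lie on one of the circles of Section \ref{symmetric}, with coordinates $\infty$, $1/(s|Y|^2)$, $0$, $t$. Label them in cyclic order by
\[
(x_1,x_2,x_3,x_4)=\begin{cases}(\eta,\eta',\xi',\xi)&\text{if }s>0,\\(\eta,\eta',\xi,\xi')&\text{if }s<0.\end{cases}
\]
Write $f_{ij}=f_k(x_i,x_j)$, and set
\[
R_1=f_{12}+f_{34}-f_{13}-f_{24},\qquad R_2=f_{14}+f_{23}-f_{13}-f_{24}.
\]
In both cases $R_2$ is the quantity to be estimated. Since $\rho_0$ gives equality in (\ref{ptolemy}), hypothesis (2) reads
\[
1\leq\tau e^{\epsilon_kR_1}+(1-\tau)e^{\epsilon_kR_2},\qquad
\tau=\frac{\rho_0(x_1,x_2)\rho_0(x_3,x_4)}{\rho_0(x_1,x_3)\rho_0(x_2,x_4)}.
\]
The distance $\rho_0(x_3,x_4)$ is comparable to $\sigma$, and the other five distances are bounded below in terms of $Z$. Thus $\tau\leq C_Z\sigma$, and by (1) we have $|R_1|,|R_2|\leq C_Z|\log\sigma|$. Expanding the exponentials gives
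\[
\tau R_1+(1-\tau)R_2\geq-C_Z\epsilon_k|\log\sigma|^2
\]
for large $k$, and the lemma follows.
\end{proof}

\subsection{}

We prove Proposition \ref{pointwise}. Hypothesis (3) controls averages of $f_k$ over open sets of pairs. We will use Lemma \ref{monotone} to control averages over smaller and smaller sets, ending with single points.

A \textit{family} is a real-analytic map $\Phi:P\to S^{(2)}$, where $P$ is a connected open subset of a Euclidean space, possibly a point. Its \textit{rank} is the largest rank of its differential. By analyticity this rank is attained outside a closed null set, so it does not change when $P$ is shrunk. We claim that for every family $\Phi$ and every integrable $\psi$ with compact support in $P$,
\begin{equation}\label{claim}
\int_P\psi\cdot(f_k\circ\Phi)\,dp\longrightarrow0 .
\end{equation}

The proof is by downward induction on the rank. If $\rank\Phi=\dim S^{(2)}$, then $\Phi_*(\psi\,dp)$ is absolutely continuous with compact support, and (\ref{claim}) follows from (3).

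Suppose now that $\rank\Phi<\dim S^{(2)}$, and that the claim holds for all families of larger rank. Using a partition of unity, we may assume that $P$ is a ball and that $\Phi(p)=(g(p)\infty,g(p)0)$ for an analytic map $g:P\to G$. We may also assume that $\psi\geq0$ and $\int\psi=1$.

\smallskip
\textit{Step 1: moving one endpoint raises the rank.} Consider the family
\[
\Phi^*(p,Y,s)=\big(g(p)\exp(s\overline Y)\infty,\ g(p)0\big),\qquad(p,Y,s)\in P\times V\times\mathbb R .
\]
Choose an open subset of $P$ on which $d\Phi$ has its largest rank and whose image is a submanifold $W$. Suppose that $\rank\Phi^*=\rank\Phi$. Then the vectors $\partial_s\Phi^*(p,Y,0)$ are tangent to $W$, and so $TW$ contains $\mathcal H\oplus0$.

If the same happened after exchanging the two coordinates of $\Phi$, then $TW$ would contain $\mathcal H\oplus\mathcal H$. This distribution is bracket generating, so $W$ would be open, which is not the case. Since $f_k$ is symmetric, we are free to exchange the coordinates and change the lift $g$ accordingly. We can therefore assume that
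\begin{equation}\label{raise}
\rank\Phi^*>\rank\Phi .
\end{equation}

\smallskip
\textit{Step 2: horizontal paths.} For $q=(Y_1,\dots,Y_J,t_1,\dots,t_J)\in V^J\times\mathbb R^J$, put $n_0=1$ and $n_j=\exp(t_1Y_1)\cdots\exp(t_jY_j)$. Define
\[
\xi=g(p)\infty,\qquad\eta_j=g(p)n_j0,\qquad\xi_j=g(p)n_{j-1}\exp(s\overline{Y_j})\infty .
\]
Note that $\Phi(p)=(\xi,\eta_0)$. Let $\Omega$ be the set of $(p,q,s)$ with $|st_j||Y_j|^2<1$ for all $j$. It is open and connected. By (\ref{sl2}),
\[
\Psi_j=(\xi_j,\eta_{j-1})\qquad\text{and}\qquad\Psi_j'=(\xi_j,\eta_j)\qquad(1\leq j\leq J)
\]
are families defined on $\Omega$. When all $t_i$ vanish, both reduce to $\Phi^*(p,Y_j,s)$. By (\ref{raise}) their ranks exceed that of $\Phi$, so (\ref{claim}) holds for them.

Let $Q=V^J\times(0,\infty)^J$, and let $\mu$ be a probability measure on $Q$ equivalent to Lebesgue measure. The map $\pi(q)=n_J0$ sends $Q$ onto $S\setminus\{\infty\}$. By Sard's theorem almost every point of $S$ is the image of a regular point of $\pi$, and so $m$ is absolutely continuous with respect to $\pi_*\mu$. Let $h(p,\cdot)$ be the density of $(g(p)^{-1})_*m$ with respect to $\pi_*\mu$, chosen jointly measurable. Put
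\[
d\nu=\psi(p)\,h(p,\pi(q))\,dp\,d\mu(q).
\]
This is an absolutely continuous probability measure on $P\times Q$. Under $\nu$ the point $p$ has density $\psi$, and conditionally on $p$ the point $\eta_J$ has law $m$. Since $\overline{f_k}\to0$ uniformly, the integral $I_k$ in (\ref{claim}) satisfies
\[
I_k=\int\big[f_k(\xi,\eta_0)-f_k(\xi,\eta_J)\big]\,d\nu+o(1).
\]
By (1), the integrand is bounded by a constant times $w(\xi,\eta_0)+w(\xi,\eta_J)$, which is $\nu$-integrable. Given $\kappa>0$, we can thus choose a compact set $Z\subset P\times Q$ on which no $Y_j$ vanishes, such that
\begin{equation}\label{telescope}
\left|I_k-\sum_{j=1}^J\int_Z\big[f_k(\xi,\eta_{j-1})-f_k(\xi,\eta_j)\big]\,d\nu\right|\leq\kappa+o(1).
\end{equation}

\smallskip
\textit{Step 3: comparison.} Take $\sigma$ so small that $Z\times[-2\sigma,2\sigma]\subset\Omega$. Apply Lemma \ref{monotone} to the $j$-th term of (\ref{telescope}), with $(g,Y,t)=(g(p)n_{j-1},Y_j,t_j)$, and average over $s\in[-2\sigma,-\sigma]$. This gives
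\[
I_k\leq\sum_{j=1}^J\frac1\sigma\int_{-2\sigma}^{-\sigma}\int_Z\big(f_k\circ\Psi_j-f_k\circ\Psi_j'\big)\,d\nu\,ds+JC_Z\sigma|\log\sigma|+\kappa+o(1).
\]
The integrals on the right tend to zero by Step 2. Letting $k\to\infty$, then $\sigma\to0$, and then $\kappa\to0$, we get $\limsup I_k\leq0$. Averaging over $s\in[\sigma,2\sigma]$ instead gives $\liminf I_k\geq0$. This proves (\ref{claim}).

\smallskip
Taking $P$ to be a point, we conclude that every sequence satisfying (1)--(3) tends to zero pointwise. To obtain uniformity, let $x_k\to x$ in $S^{(2)}$, and write $x_k=g_kx$ with $g_k\to1$ in $G$. We check that the functions $f_k\circ g_k$ again satisfy (1)--(3).

Condition (1) holds because the $g_k$ are uniformly bi-Lipschitz. Condition (2) holds because $g_k$ preserves the cross ratios of $\rho_0$. Weak convergence persists because $G$ acts continuously on $L^1$. Finally, the density of $(g_k)_*m$ with respect to $m$ tends to $1$ uniformly, so the averages of $f_k\circ g_k$ still tend to zero uniformly. Hence $f_k(x_k)=(f_k\circ g_k)(x)\to0$. The same argument applies to any subsequence, which proves Proposition \ref{pointwise}. \qed

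\subsection{}

We can now establish (\ref{linear}). Let $F_k$ be the set of nontrivial elements of word length at most $k$.

\begin{prop}\label{stable}
There is $k\geq2$ such that every action on a complete $\CAT(-1)$ space with $D_{F_k}(X)\leq1/k$ is admissible and satisfies $\|u_X\|\leq kD_{F_k}(X)$.
\end{prop}

\begin{proof}
Otherwise there is a counterexample $X_k$ for each $k\geq2$. Then $\ell_{X_k}\to\ell_0$ pointwise. By Lemma \ref{uniform}, $X_k$ is admissible for large $k$. Writing $u_k=u_{X_k}$, we must therefore have
\[
\epsilon_k:=\|u_k\|>kD_{F_k}(X_k).
\]

We first check that $\epsilon_k\to0$. The metrics $\rho_{X_k}$ satisfy (\ref{holder}) with a common $\lambda$. So the kernels $\log(\rho_{X_k}/\rho_0)$ have bounded norms and, by the triangle inequality, are equicontinuous on compact subsets of $S^{(2)}$. By uniform integrability their averages are equicontinuous on $S$. Thus the $u_k$ also have bounded norms and are locally equicontinuous. By (\ref{periods}) and Proposition \ref{weak} they tend to zero weakly, and hence uniformly on compact sets. Lemma \ref{local} gives $\epsilon_k\to0$.

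Now put $f_k=u_k/\epsilon_k$. These are normalized kernels of norm one, and $|\per_{f_k}|\leq1/k$ on $F_k$. By Proposition \ref{weak}, $f_k\to0$ weakly. Since $\rho_0e^{\epsilon_kf_k}=\rho_0e^{u_k}$ satisfies the Ptolemy inequality, Proposition \ref{pointwise} shows that $|f_k|_r\to0$. Lemma \ref{local} then gives $\|f_k\|\to0$, a contradiction.
\end{proof}

Fix this $k$ and take $F=F_k$. If $D_F(X)\leq1/k$, then (\ref{linear}) follows from Proposition \ref{stable}, equation (\ref{periods}) and the last inequality of Lemma \ref{local}.

If $D_F(X)>1/k$, we use that $F$ contains $A^2\setminus\{1\}$. By (\ref{bochi}), some point of $X$ is moved at most $C+D_F(X)$ by each generator. Hence
\[
0\leq\ell_X(\gamma)\leq C(1+D_F(X))\ell_0(\gamma)\leq C(k+1)D_F(X)\ell_0(\gamma),
\]
and (\ref{linear}) holds in this case as well.

\subsection{}

Suppose that $D_F(X)=0$. Then $u_X=0$ by Proposition \ref{stable}, so $\rho_X(\xi,\eta)=\rho_0(\xi,\eta)e^{a(\xi)+a(\eta)}$ for some function $a$. The embedding is now given by Bourdon's extension theorem \cite{b96}. We include the short argument, to make clear that $X$ need not be proper.

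For $x\in H$ and $p\in X$, put $b_\xi(p)=\beta_{\phi\xi}(p)-2a(\xi)-\beta_\xi(x)$. By (\ref{change}),
\begin{equation}\label{conformal}
\rho_p(\phi\xi,\phi\eta)=\rho_x(\xi,\eta)\exp\left(-\tfrac12b_\xi(p)-\tfrac12b_\eta(p)\right).
\end{equation}
Fix $x$, and let $\xi^*$ be the point opposite to $\xi$ as seen from $x$. By (\ref{conformal}), $b_\xi+b_{\xi^*}$ is nonnegative, and it vanishes exactly on the geodesic from $\phi\xi$ to $\phi\xi^*$. So there is a unique point $p_\xi$ at which both $b_\xi$ and $b_{\xi^*}$ vanish.

Suppose that the directions of $\xi$ and $\zeta$ at $x$ span a plane of curvature $-1$. This plane is tangent to a totally geodesic hyperbolic plane, so $\rho_x(\xi,\zeta)^2+\rho_x(\xi^*,\zeta)^2=1$. At $p=p_\xi$, the angles that $\phi\zeta$ makes with $\phi\xi$ and $\phi\xi^*$ add up to at least $\pi$. Therefore (\ref{conformal}) and (\ref{angle}) give
\[
e^{-b_\zeta(p)}=\rho_p(\phi\xi,\phi\zeta)^2+\rho_p(\phi\xi^*,\phi\zeta)^2\geq1 .
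\]
So $b_\zeta(p)\leq0$, and likewise $b_{\zeta^*}(p)\leq0$. Both must then vanish, which means that $p_\xi=p_\zeta$.

Given any two directions at $x$, there is a third that lies in a plane of curvature $-1$ with each of them. Indeed, the $(-4)$-eigenspace of the Jacobi operator of a unit vector has dimension less than $\frac12\dim H$, and we can take any direction orthogonal to the two eigenspaces. Thus $\iota(x)=p_\xi$ does not depend on $\xi$.

By construction $\iota$ maps each geodesic isometrically onto a geodesic, so it is an isometric embedding. By (\ref{conformal}), $\iota(x)$ is the only point $p$ with $\rho_p(\phi\,\cdot,\phi\,\cdot)=\rho_x$, so $\iota$ is equivariant. This proves Theorem \ref{main}.

For Theorem \ref{riem}, take $X$ to be the universal cover of $N$. The closed aspherical manifolds $M$ and $N$ have the same dimension. The image of $\iota$ is therefore open, by invariance of domain. It is also closed, so $\iota$ is onto and descends to the required isometry. \qed

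\section{Proof of Theorem \ref{unmarked}}\label{proofunmarked}

We use three known results.
\begin{enumerate}
\item A closed $n$-manifold of curvature at most $-1$ has volume at most a dimensional constant times its simplicial volume, which is a homotopy invariant (Thurston; see \cite[Section 0.3]{gromov}).
\item For a proper cocompact action of $\Gamma$ on a proper $\CAT(-1)$ space, the critical exponent equals the exponential growth rate of the number of conjugacy classes of translation length less than $R$ \cite{ck}.
\item If $\dim H\geq3$, this exponent is at least that of the action on $H$, and equality implies that the space contains a $\Gamma$-invariant isometric copy of $H$ \cite[Theorem 0.3]{b96}.
\end{enumerate}

Suppose that the theorem is false. Then there are manifolds $N_k$, homotopy equivalent but not isometric to $M$, with curvature at most $-1$ and with the same length spectrum as $M$ up to $k$. For large $k$ they have the same systole as $M$, and hence the same injectivity radius $i$. Their balls of radius at most $i$ have at least the Euclidean volume, while their total volumes are bounded by (1). A subsequence therefore converges in the Gromov--Hausdorff sense to a compact geodesic space $N_\infty$. Balls of radius $i/4$ in $N_k$ are convex and $\CAT(-1)$, so $N_\infty$ is locally $\CAT(-1)$. Its universal cover $X$ is a proper $\CAT(-1)$ space \cite{bh}.

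For large $k$, the Gromov--Hausdorff approximations transfer polygonal loops with sides shorter than $i/100$ between $N_\infty$ and $N_k$. Small balls in both spaces are convex, so this defines mutually inverse isomorphisms of the fundamental groups. Subdivide a closed geodesic in either space into segments of length between $i/400$ and $i/200$. The transfer then changes its length by a factor $1+o(1)$. Identifying $\pi_1(N_\infty)$ with $\Gamma$, we obtain markings of the $N_k$ for which
\[
\ell_{N_k}(\gamma)\to\ell_X(\gamma)\qquad\text{for every }\gamma\in\Gamma .
\]

Any finite collection of conjugacy classes with $\ell_X<R$ also has $\ell_{N_k}<R$ for large $k$. So the number of classes with $\ell_X<R$ is at most the number with $\ell_0<R$. By (2) and (3), $X$ contains an invariant copy of $H$. Mostow rigidity now gives $\ell_X=\ell_0$.

Let $F$ be the set from Theorem \ref{riem}, and let $\gamma\in F$. The numbers $\ell_{N_k}(\gamma)$ converge to $\ell_0(\gamma)$. For large $k$ they belong to the set of lengths of $M$, which is discrete, and so they equal $\ell_0(\gamma)$. Since $F$ is finite, Theorem \ref{riem} shows that $N_k$ is isometric to $M$ for large $k$. This is a contradiction. \qed

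\section{Examples Where Finitely Many Lengths Do Not Suffice}\label{examples}

The following is the standard perturbation recalled in the introduction (see \cite{cr}), with the curvature bound kept in view.

\begin{prop}\label{flexible}
Let $(N,g)$ be a closed manifold with sectional curvature at most $\kappa<0$. Suppose that at some point all sectional curvatures are strictly less than $\kappa$. For each finite set $F$ of free homotopy classes there is a metric $g'$, not isometric to $g$, with curvature at most $\kappa$ and with the same lengths as $g$ on $F$.
\end{prop}

\begin{proof}
Choose a closed ball that misses the closed geodesics of $F$, and on which the curvature is strictly less than $\kappa$. Let $\chi\geq0$ be a nonzero smooth function supported in this ball, and put $g'=e^{t\chi}g$. For small $t>0$ the curvature is still at most $\kappa$, and the volume is larger than that of $g$. The closed geodesics of $F$ remain geodesics of the same length. By negative curvature they are the only closed geodesics in their classes.
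\end{proof}

Taking $N=M$ and $-1<\kappa<0$ shows that the curvature bound in Theorem \ref{riem} is sharp. Taking $\kappa=-1$ shows, together with Theorem \ref{riem}, that a closed surface of curvature at most $-1$ is determined among such surfaces by finitely many marked lengths if and only if it is hyperbolic.

The linear rate in (\ref{linear}) is also sharp. Multiplying the distance function of $H$ by $1-\epsilon$ gives a $\CAT(-1)$ space for which both sides of (\ref{linear}) are constant multiples of $\epsilon$.

\end{document}
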